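\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[The sharp distortion exponent]{The Sharp Distortion Exponent for Spaces of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exponent in Bourgain's embedding theorem cannot be lowered by allowing nonpositively curved targets. For every $N\geq16$ there is a metric space $\mathcal M$ with at most $N$ points whose distortion in every $\CAT$ space $X$ satisfies
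\[
c_X(\mathcal M)\geq\frac{c\,\log N}{(\log\log N)^{5}},
\]
where $c>0$ is universal. The previous lower bound had order $\sqrt{\log N}$, and Bourgain's upper bound is $O(\log N)$. The proof rests on a new form of the sharp metric cotype inequality, in which a jump of length $L$ is controlled by only $\exp(O((\log L)^5))$ unit increments. We also obtain the lower bound $(\log N)^{1-o(1)}$ for every target with sharp metric cotype. For these targets, this is the optimal exponent in the dichotomy theorem of Mendel and Naor. As an application, there is a finitely generated solvable group whose Lipschitz maps into $\CAT$ spaces all have at most polylogarithmic compression.
\end{abstract}

\subjclass[2020]{Primary 46B85; Secondary 30L05, 53C23, 20F65}
\keywords{Metric cotype, $\CAT$ space, bi-Lipschitz distortion, Ribe program}

\maketitle

\section{Introduction}

By the Maurey--Pisier theorem \cite{MP}, a Banach space either contains almost isometric copies of all finite-dimensional normed spaces or has finite Rademacher cotype. One goal of the Ribe program \cite{NaorSurvey} is to understand the corresponding alternative for metric spaces, together with its quantitative form. For metric spaces $\mathcal M$ and $X$, let $c_X(\mathcal M)$ be the infimum of $\|h\|_{\Lip}\|h^{-1}\|_{\Lip}$ over all injections $h:\mathcal M\to X$, and put
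\[
D_N(X)=\sup\{c_X(\mathcal M):2\leq|\mathcal M|\leq N\},\qquad
\alpha(X)=\liminf_{N\to\infty}\frac{\log D_N(X)}{\log\log N}.
\]
We call $\alpha(X)$ the \emph{distortion exponent} of $X$. Bourgain \cite{Bourgain} proved that $D_N(\ell_2)=O(\log N)$. Linial, London, and Rabinovich \cite{LLR} used expander graphs to show that this order is attained.

Mendel and Naor \cite{MN} found a metric form of the Maurey--Pisier theorem by means of the following invariant.

\begin{definition}[Mendel--Naor]
Let $1\leq q<\infty$. A metric space $(X,d)$ has \emph{metric cotype} $q$ with constant $\Gamma$ if to each $n\geq1$ there corresponds an even integer $m$ such that
\begin{equation}\label{eq:cotype}
\sum_{j=1}^n\E_x\,d\Bigl(f\bigl(x+\tfrac m2e_j\bigr),f(x)\Bigr)^q
\leq\Gamma^qm^q\,\E_{x,\varepsilon}\,d\bigl(f(x+\varepsilon),f(x)\bigr)^q
\end{equation}
for all $f:\Z_m^n\to X$. Here $x\in\Z_m^n$ and $\varepsilon\in\{-1,0,1\}^n$ are independent and uniform. Following \cite{EMN}, the metric cotype is called \emph{sharp} if one can take $m\leq Kn^{1/q}$ with $K$ independent of $n$.
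\end{definition}

Their dichotomy theorem \cite{MN} states that either $D_N(X)=1$ for every $N$, or $\alpha(X)>0$. The exponent supplied by its proof depends on $X$ and may be close to $0$. This leaves open whether a target that is not universal can do better than Hilbert space; see \cite{Mendel,MN15}.

\begin{problem}[The metric cotype dichotomy problem]\label{prob}
Suppose that $D_N(X)>1$ for some $N$. Must $D_N(X)$ grow at least like $\log N$? In particular, must $\alpha(X)\geq1$?
\end{problem}

The answer is positive whenever there are expanders with respect to $X$. This covers Banach spaces of nontrivial type, by Lafforgue \cite{Lafforgue} (see also \cite{MN14}), and Banach spaces whose unit ball embeds uniformly into Hilbert space, by Ozawa \cite{Ozawa}.

Spaces of nonpositive curvature are a principal class to which this argument has not been extended. No family of graphs is known to be an expander with respect to all $\CAT$ spaces; see \cite{MN15}. In fact Kondo \cite{Kondo}, following Gromov, embedded expanders of logarithmic girth into $\CAT$ spaces with bounded distortion. The quadrilateral inequality and Enflo's argument \cite{Enflo} show that the Hamming cube with $N$ points has distortion at least $\sqrt{\log_2N}$ in every $\CAT$ space. To our knowledge, no lower bound of larger order was available. It therefore remained possible that every $N$-point metric space embeds into some $\CAT$ space with distortion $O(\sqrt{\log N})$.

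Meanwhile, the scale $m$ in \eqref{eq:cotype} has become much better understood. Eskenazis, Mendel, and Naor \cite{EMN} proved sharp metric cotype $q$ for $q$-barycentric spaces, which include complete $\CAT$ spaces when $q=2$. Cheng, Wang, and Xiang \cite{CWX} obtained sharp metric cotype $2$ for $L_1$, and Jiao, Luo, and Wu \cite{JLW} did so for the Schatten trace class. On the other hand, Cheng and Liu \cite{CL} constructed a coarsely universal Banach space of finite cotype, and such a space cannot have sharp metric cotype. A direct application of the sharp inequality does not approach Problem~\ref{prob}. The torus $\Z_m^n$ has at least $2^n$ points, and \eqref{eq:cotype} certifies a distortion of order only $n^{1/q}$, whatever the value of $m$.

Our main result closes the gap for $\CAT$ targets up to a power of $\log\log N$.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ with the following property. For every $N\geq16$ there is a metric space $\mathcal M$ with at most $N$ points such that every $\CAT$ space $X$ satisfies
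\[
c_X(\mathcal M)\geq\frac{c\,\log N}{(\log\log N)^5}.
\]
One can take $\mathcal M$ to be an abelian group with an invariant metric.
\end{theorem}

Hilbert space is $\CAT$, so the exponent of $\log N$ is optimal by Bourgain's theorem. Theorem~\ref{thm:main} is derived from the following sparse version of \eqref{eq:cotype}.

\begin{theorem}\label{thm:sparse}
Let $k\geq2$ and $\Omega=\{1,\ldots,16k^2\}^k$. There is a random vector $w\in\{0,1\}^\Omega$, taking at most $(2k)^{32k^4}$ values, such that for every $\CAT$ space $X$, every $m\geq1$, and every $f:\Z_m^\Omega\to X$,
\begin{equation}\label{eq:sparse}
\Bigl(\E_{x,I}\,d\bigl(f(x+2^ke_I),f(x)\bigr)^2\Bigr)^{1/2}
\leq4e\Bigl(\E_{x,w}\,d\bigl(f(x+w),f(x)\bigr)^2\Bigr)^{1/2}.
\end{equation}
Here $x\in\Z_m^\Omega$ and $I\in\Omega$ are uniform, and $x,I,w$ are independent.
\end{theorem}

For comparison, the sharp metric cotype $2$ inequality controls a jump of length $L=2^k$, with a bounded constant, by a number of increments that is exponential in $L^2$. Theorem~\ref{thm:sparse} also yields a finitely generated solvable group with at most polylogarithmic compression in every $\CAT$ space; see Corollary~\ref{cor:group}.

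With a larger lower-order loss, the sharp scale alone forces the optimal exponent. For Banach spaces, even a failure of coarse universality for $\ell_q(X)$ is enough.

\begin{theorem}\label{thm:general}
Let $1\leq q<\infty$.
\begin{enumerate}
\item[(i)] If a metric space $X$ has sharp metric cotype $q$ with constants $\Gamma$ and $K$, then there is $C=C(q,\Gamma,K)$ such that, for all large $N$,
\[
D_N(X)\geq e^{-C\sqrt{\log\log N}}\log N .
\]
In particular, $\alpha(X)\geq1$.
\item[(ii)] Let $X$ be a Banach space and suppose that $0<\theta<1-\alpha(X)$. Then there is $c>0$ such that every finite connected graph $(V,d_V)$ admits a map $f:V\to\ell_q(X)$ with
\[
c\,d_V(u,v)^\theta\leq\|f(u)-f(v)\|\leq d_V(u,v)\qquad(u,v\in V).
\]
\end{enumerate}
\end{theorem}

Thus the question on the exponent in Problem~\ref{prob} has a positive answer for all spaces with sharp metric cotype. We do not know whether the lower-order factors can be removed. Our results also leave the problem open for coarsely universal targets, such as the space of \cite{CL} and the Wasserstein spaces of \cite{ANN}.

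Let us outline the proofs. Iterating a Poincar\'e inequality along the factors of a tensor product multiplies the lengths of the jumps, while the logarithms of the numbers of increments only add. When there are few increments, a random quotient of the torus is small and still keeps the long jumps long. This gives Theorem~\ref{thm:general}. Quotients by codes and lattices were used for distortion lower bounds by Khot and Naor \cite{KN}.

That iteration loses a constant factor at each step. To avoid the loss in $\CAT$ spaces, we replace the distance between two points by the standard deviation $\sigma(Z)$ of a random point $Z\cdot y$ in an orbit of an abelian group. We prove that
\[
\Bigl(\frac1n\sum_{i=1}^n\sigma(2Z_i)^2\Bigr)^{1/2}\leq\Bigl(1+\frac4{\sqrt n}\Bigr)\sigma(Z_1+\cdots+Z_n)
\]
for independent $Z_1,\ldots,Z_n$. We also show that passing to a sample of $s$ points costs at most a factor $s/(s-1)$. Both constants are close to $1$, so the two operations can be alternated $k$ times at bounded total cost.

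The first estimate refines the barycenter argument of \cite{EMN}. The second uses the leave-one-out stability argument from statistical learning; see \cite{BE}. Alternating an improving step with a sparsifying step is in the spirit of the zigzag constructions of \cite{RVW,MN14}.

Section~\ref{sec:prelim} recalls the one property of $\CAT$ spaces that we need. Section~\ref{sec:operations} treats the two operations, and Section~\ref{sec:sparse} combines them to prove Theorem~\ref{thm:sparse}. Section~\ref{sec:quotient} constructs the finite quotients and carries out the tensor iteration. Theorems~\ref{thm:main} and~\ref{thm:general} are proved in Section~\ref{sec:proof}, which ends with the application to groups.

We write $[n]=\{1,\ldots,n\}$ and $\Z_m=\Z/m\Z$. Logarithms are natural, and all random variables take finitely many values. For a finite set $\Omega$, the coordinate vectors of $\Z^\Omega$ are denoted by $e_I$, $I\in\Omega$. Integer vectors are reduced modulo $m$ when they are regarded as elements of $\Z_m^\Omega$.

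\section{Preliminaries}\label{sec:prelim}

We say that a metric space $(Y,d)$ satisfies the \emph{variance inequality} if for every random point $P\in Y$ there is a point $b\in Y$ such that
\begin{equation}\label{eq:variance}
\E\,d(P,z)^2\geq\E\,d(P,b)^2+d(b,z)^2\qquad\text{for all }z\in Y.
\end{equation}
The point $b$ is then the unique minimizer of $z\mapsto\E\,d(P,z)^2$, and it is called the \emph{barycenter} of $P$. Every complete $\CAT$ space satisfies the variance inequality \cite[Propositions~4.3 and~4.4]{Sturm}. The completion of a $\CAT$ space is again $\CAT$ \cite[Corollary~II.3.11]{BH}, so our targets may be assumed complete.

For $f:\Z_m^\Omega\to X$, $a\in\Z^\Omega$, and $1\leq q<\infty$, set
\[
|a|_{f,q}=\Bigl(\E_x\,d\bigl(f(x+a),f(x)\bigr)^q\Bigr)^{1/q}.
\]
Let $Y$ be the set of all maps $\Z_m^\Omega\to X$, with the metric
\[
d_Y(f,g)=\bigl(\E_x\,d(f(x),g(x))^2\bigr)^{1/2}.
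\]
If $X$ satisfies the variance inequality, then so does $Y$: take the barycenter separately at each $x$ and average \eqref{eq:variance} over $x$. The group $\Z^\Omega$ acts on $Y$ by the isometries $(a\cdot f)(x)=f(x+a)$, and
\begin{equation}\label{eq:displacement}
d_Y(a\cdot f,f)=|a|_{f,2}.
\end{equation}

\section{The doubling and sampling operations}\label{sec:operations}

Throughout this section, an abelian group $A$ acts by isometries on a metric space $(Y,d)$ that satisfies the variance inequality, and a point $y\in Y$ is fixed. For a random element $Z$ of $A$, define
\[
\sigma(Z)=\min_{z\in Y}\bigl(\E\,d(Z\cdot y,z)^2\bigr)^{1/2}.
\]
For a list $a_1,\ldots,a_s\in A$, possibly with repetitions, we write
\[
\sigma\bigl[(a_r)_{r\in[s]}\bigr]=\min_{z\in Y}\Bigl(\frac1s\sum_{r=1}^sd(a_r\cdot y,z)^2\Bigr)^{1/2}.
\]
This is the value of $\sigma$ at a uniformly chosen entry of the list.

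\begin{lemma}[Doubling]\label{lem:doubling}
If $Z_1,\ldots,Z_n$ are independent random elements of $A$, then
\begin{equation}\label{eq:doubling}
\Bigl(\frac1n\sum_{i=1}^n\sigma(2Z_i)^2\Bigr)^{1/2}
\leq\Bigl(1+\frac4{\sqrt n}\Bigr)\sigma(Z_1+\cdots+Z_n).
\end{equation}
\end{lemma}

\begin{proof}
Put $U_0=0$ and $U_i=Z_1+\cdots+Z_i$. Let $b_i$ be the barycenter of $U_i\cdot y$, and set
\[
\sigma_i=\sigma(U_i),\qquad
\delta_i=\bigl(\E\,d(Z_i\cdot b_{i-1},b_i)^2\bigr)^{1/2}.
\]
For $a\in A$, apply \eqref{eq:variance} to $P=U_{i-1}\cdot y$ and $z=(-a)\cdot b_i$. Since $a$ acts isometrically,
\[
\E\,d\bigl((a+U_{i-1})\cdot y,b_i\bigr)^2\geq\sigma_{i-1}^2+d(a\cdot b_{i-1},b_i)^2.
\]
We average over $a=Z_i$, which is independent of $U_{i-1}$. This gives $\sigma_i^2\geq\sigma_{i-1}^2+\delta_i^2$. Hence
\begin{equation}\label{eq:telescoping}
\max_{0\leq i\leq n}\sigma_i=\sigma_n
\qquad\text{and}\qquad
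\sum_{i=1}^n\delta_i^2\leq\sigma_n^2.
\end{equation}

Fix $i\in[n]$ and write $b=b_{i-1}$. Choose a value $a_0$ of $Z_i$ and a value $u$ of $U_{i-1}$ such that
\[
d(a_0\cdot b,b_i)\leq\delta_i,\qquad d(u\cdot y,b)\leq\sigma_{i-1}\leq\sigma_n.
\]
Because $A$ is abelian, every $a\in A$ satisfies
\begin{align*}
d\bigl((2a)\cdot b,(2a_0)\cdot b\bigr)
&\leq d\bigl((2a)\cdot b,(a+a_0)\cdot b\bigr)+d\bigl((a+a_0)\cdot b,(2a_0)\cdot b\bigr)\\
&=2d(a\cdot b,a_0\cdot b)\leq2d(a\cdot b,b_i)+2\delta_i.
\end{align*}
The point $z=(2a_0-u)\cdot b$ does not depend on $a$, and
\begin{align*}
d\bigl((2a)\cdot y,z\bigr)
&=d\bigl((2a+u)\cdot y,(2a_0)\cdot b\bigr)\\
&\leq d(u\cdot y,b)+d\bigl((2a)\cdot b,(2a_0)\cdot b\bigr)
\leq\sigma_n+2\delta_i+2d(a\cdot b,b_i).
\end{align*}
Taking the $L_2$ norm over $a=Z_i$, we get $\sigma(2Z_i)\leq\sigma_n+4\delta_i$. Minkowski's inequality in $i$ and \eqref{eq:telescoping} now give \eqref{eq:doubling}.
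\end{proof}

The sum $Z_1+\cdots+Z_n$ can take exponentially many values. The next lemma replaces it by a short list.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $s\geq2$, and let $Z^{(1)},\ldots,Z^{(s)}$ be independent copies of a random element $Z$ of $A$. Then
\begin{equation}\label{eq:sampling}
\sigma(Z)\leq\frac s{s-1}\Bigl(\E\,\sigma\bigl[(Z^{(r)})_{r\in[s]}\bigr]^2\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix an outcome of the sample and put $y_r=Z^{(r)}\cdot y$. Let $b$ be the barycenter of $y_1,\ldots,y_s$ with equal weights. Let $b^{(r)}$ be the barycenter of the same list with its $r$th entry removed. Two applications of \eqref{eq:variance} give
\begin{align*}
\sum_{l=1}^sd(y_l,b^{(r)})^2&\geq\sum_{l=1}^sd(y_l,b)^2+s\,d(b,b^{(r)})^2,\\
\sum_{l\neq r}d(y_l,b)^2&\geq\sum_{l\neq r}d(y_l,b^{(r)})^2+(s-1)\,d(b,b^{(r)})^2.
\end{align*}
Write $u=d(y_r,b^{(r)})$ and $v=d(y_r,b)$. Adding the two inequalities and using the triangle inequality, we obtain
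\[
u^2-v^2\geq(2s-1)\,d(b,b^{(r)})^2\geq(2s-1)(u-v)^2.
\]
If $u>v$, division by $u-v$ yields $(s-1)u\leq sv$. This is also true if $u\leq v$. Thus
\begin{equation}\label{eq:stability}
d(y_r,b^{(r)})\leq\frac s{s-1}\,d(y_r,b).
\end{equation}

Now let the sample vary. The point $b^{(r)}$ is independent of $y_r$, so the definition of $\sigma$ gives $\sigma(Z)^2\leq\E\,d(y_r,b^{(r)})^2$. Inserting \eqref{eq:stability} and averaging over $r$ proves \eqref{eq:sampling}.
\end{proof}

\section{The sparse metric cotype inequality}\label{sec:sparse}

Fix $k\geq2$, and put
\[
n=16k^2,\qquad s=2k,\qquad\Omega=[n]^k.
\]
For $0\leq j\leq k$ we define a random list $w^j=(w_r^j)_{r\in[s]}$ of functions $[n]^j\to\{0,1\}$. The set $[n]^0$ is a single point, and we start with
\[
w_r^0=0\quad(r\leq k),\qquad w_r^0=1\quad(r>k).
\]
Let $\tau_1,\ldots,\tau_k$ be independent uniformly random maps $[s]\times[n]\to[s]$, and set
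\begin{equation}\label{eq:recursion}
w_r^{j+1}(I,i)=w^j_{\tau_{j+1}(r,i)}(I),\qquad I\in[n]^j,\ i\in[n].
\end{equation}
Finally, let $w=w_1^k\in\{0,1\}^\Omega$. This vector is determined by $\tau_1,\ldots,\tau_k$, so it takes at most $s^{snk}=(2k)^{32k^4}$ values. All of $w_1^k,\ldots,w_s^k$ have the same law as $w$.

For $u:[n]^j\to\Z$ and $J\in[n]^{k-j}$, let $u\otimes e_J\in\Z^\Omega$ be the vector that equals $u(I)$ at $(I,J)$, for each $I\in[n]^j$, and vanishes elsewhere. Then \eqref{eq:recursion} reads
\begin{equation}\label{eq:sum}
w_r^{j+1}\otimes e_J=\sum_{i=1}^nw^j_{\tau_{j+1}(r,i)}\otimes e_{(i,J)},
\qquad J\in[n]^{k-j-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We may assume that $X$ is complete. We use Section~\ref{sec:operations} with $A=\Z^\Omega$, with the space $Y$ of Section~\ref{sec:prelim}, and with $y=f$. For $0\leq j\leq k$, define
\[
\Lambda_j=\Bigl(\E_{w^j,J}\,\sigma\bigl[(2^{k-j}w_r^j\otimes e_J)_{r\in[s]}\bigr]^2\Bigr)^{1/2},
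\]
where $J$ is uniform on $[n]^{k-j}$ and independent of $w^j$.

{\bf Step I. The two ends.} When $j=0$, half of the entries of the list are $0$ and the other half are $2^ke_J$. Any three points $y,y',z$ of a metric space satisfy
\[
\tfrac12d(y,z)^2+\tfrac12d(y',z)^2\geq\tfrac14d(y,y')^2.
\]
When $j=k$, we may test the minimum defining $\sigma$ at $z=f$. In view of \eqref{eq:displacement}, these two observations give
\begin{equation}\label{eq:ends}
\Lambda_0^2\geq\frac14\,\E_I\,|2^ke_I|_{f,2}^2,
\qquad
\Lambda_k^2\leq\E_w\,|w|_{f,2}^2.
\end{equation}

{\bf Step II. Passing from $j$ to $j+1$.} Let $0\leq j<k$, and fix the list $w^j$ and the index $J\in[n]^{k-j-1}$. Take independent uniform elements $\beta_1,\ldots,\beta_n$ of $[s]$, and put
\[
Z_i=2^{k-j-1}w^j_{\beta_i}\otimes e_{(i,J)},\qquad Z=Z_1+\cdots+Z_n.
\]
The $Z_i$ are independent, and
\[
\sigma(2Z_i)=\sigma\bigl[(2^{k-j}w_r^j\otimes e_{(i,J)})_{r\in[s]}\bigr].
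\]
By \eqref{eq:sum}, the vectors $2^{k-j-1}w_r^{j+1}\otimes e_J$, $r\in[s]$, viewed as functions of $\tau_{j+1}$, are independent copies of $Z$. Since $4/\sqrt n=1/k$, Lemmas~\ref{lem:doubling} and~\ref{lem:sampling} yield
\begin{align*}
&\frac1n\sum_{i=1}^n\sigma\bigl[(2^{k-j}w_r^j\otimes e_{(i,J)})_{r\in[s]}\bigr]^2\\
&\qquad\leq\Bigl(1+\frac1k\Bigr)^2\Bigl(\frac{2k}{2k-1}\Bigr)^2\,
\E_{\tau_{j+1}}\sigma\bigl[(2^{k-j-1}w_r^{j+1}\otimes e_J)_{r\in[s]}\bigr]^2.
\end{align*}
Averaging over $w^j$ and $J$, we obtain
\begin{equation}\label{eq:step}
\Lambda_j\leq\Bigl(1+\frac1k\Bigr)\Bigl(1-\frac1{2k}\Bigr)^{-1}\Lambda_{j+1}.
\end{equation}

{\bf Step III. Iteration.} We have $(1+1/k)^k\leq e$, and Bernoulli's inequality gives $(1-1/(2k))^k\geq1/2$. Therefore \eqref{eq:step} implies $\Lambda_0\leq2e\Lambda_k$. Together with \eqref{eq:ends}, this is \eqref{eq:sparse}.
\end{proof}

\section{The finite quotients}\label{sec:quotient}

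The tori in Theorem~\ref{thm:sparse} are much too large for Theorem~\ref{thm:main}. We shrink them by the counting argument behind the Gilbert--Varshamov bound.

\begin{lemma}\label{lem:quotient}
Let $\Omega$ be a finite set and let $1\leq L\leq B$ be integers. Let $S\subseteq\{-1,0,1\}^\Omega$ and $T\subseteq\Z^\Omega$ be nonempty, with $L\leq\|t\|_\infty\leq B$ for all $t\in T$. Then there are a prime $p$, a surjective homomorphism $\pi:\Z_p^\Omega\to G$, and an integer-valued invariant metric $\rho$ on $G$ with the following properties.
\begin{enumerate}
\item[(a)] $\rho(\pi w,0)\leq1$ for all $w\in S$, and $\rho(\pi t,0)=L$ for all $t\in T$.
\item[(b)] Each closed ball of integer radius $r<L$ has at most $(2|S|+1)^r$ points, and
\[
|G|\leq4B\,|T|\,(2|S|+1)^{L-1}.
\]
\item[(c)] Let $X$ be a metric space, $1\leq q<\infty$, and $C>0$. Suppose that some random vectors $t\in T$ and $w\in S$ satisfy
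\begin{equation}\label{eq:hypothesis}
\E\,|t|_{f,q}^q\leq C^q\,\E\,|w|_{f,q}^q\qquad\text{for all }f:\Z_p^\Omega\to X.
\end{equation}
Then for every $h:G\to X$ there are $g,g'\in G$ with $\rho(g,g')=L$ and $d(h(g),h(g'))\leq C\|h\|_{\Lip}$. In particular, $c_X(G,\rho)\geq L/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertrand's postulate there is a prime $p$ with $2B<p<4B$. Let $\Sigma$ be the set of sums of at most $L-1$ elements of $S\cup(-S)$, so that $|\Sigma|\leq(2|S|+1)^{L-1}$. For $t\in T$ and $v\in\Sigma$ we have
\[
1\leq\|t-v\|_\infty<2B<p.
\]
Hence $t-v$ is nonzero modulo $p$.

Let $l$ be the least integer with $p^l>|T||\Sigma|$. A uniformly random linear map $\Z_p^\Omega\to\Z_p^l$ annihilates a given nonzero vector with probability $p^{-l}$. By the union bound, some linear map $\pi$ annihilates none of the vectors $t-v$. Let $G$ be its image. Then $|G|\leq p^l\leq p|T||\Sigma|$.

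For $g\in G$, let $\|g\|$ be the least number of elements of $\pi(S)\cup\pi(-S)$ whose sum is $g$, with $\|g\|=\infty$ if there is no such sum. Put
\[
\rho(g,g')=\min\{\|g-g'\|,L\}.
\]
This is an invariant metric. Since $\pi(T)$ and $\pi(\Sigma)$ are disjoint, (a) holds. Counting sums gives the bound on balls in (b).

For (c), apply \eqref{eq:hypothesis} to $f=h\circ\pi$. By (a), $|w|_{f,q}\leq\|h\|_{\Lip}$ for every $w\in S$. Consequently there are $x\in\Z_p^\Omega$ and $t\in T$ with
\[
d\bigl(h(\pi x+\pi t),h(\pi x)\bigr)\leq C\|h\|_{\Lip}.
\]
The points $\pi x+\pi t$ and $\pi x$ are at distance $L$ by (a).
\end{proof}

For general targets we replace Theorem~\ref{thm:sparse} by a tensor power argument. Let $V$ be a finite connected graph with path metric $d_V$, let $R\geq1$ be an integer, and let $C>0$. We say that $X$ satisfies an \emph{$(R,C)$-inequality on $V$ with exponent $q$} if there are random pairs of vertices $(u,u')$ and $(v,v')$ such that $d_V(u,u')\geq R$ and $d_V(v,v')\leq1$ always hold, and
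\begin{equation}\label{eq:poincare}
\E\,d\bigl(h(u),h(u')\bigr)^q\leq C^q\,\E\,d\bigl(h(v),h(v')\bigr)^q
\qquad\text{for all }h:V\to X.
\end{equation}

\begin{proposition}\label{prop:tensor}
Suppose that $X$ satisfies an $(R,C)$-inequality on $V$ with exponent $q$. Then for every integer $k\geq1$,
\[
D_N(X)\geq(R/C)^k\qquad\text{whenever}\qquad\log N\geq5kR^k\log|V|.
\]
\end{proposition}

\begin{proof}
The Fr\'echet map $\varphi:V\to\Z^V$, $\varphi(z)=(d_V(z,z'))_{z'\in V}$, is an isometry for the $\ell_\infty$ norm. Let $t_1,\ldots,t_k$ be copies of $\varphi(u)-\varphi(u')$ and let $w_1,\ldots,w_k$ be copies of $\varphi(v)-\varphi(v')$, all independent. Put $\Omega=V^k$, and fix $m\geq1$ and $f:\Z_m^\Omega\to X$.

Let $\psi:\Z^V\to\Z^\Omega$ be a homomorphism. Apply \eqref{eq:poincare} to $h(z)=f(x+\psi\varphi(z))$ and average over $x\in\Z_m^\Omega$. By translation invariance of the uniform measure,
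\[
\E\,|\psi(t_j)|_{f,q}^q\leq C^q\,\E\,|\psi(w_j)|_{f,q}^q.
\]
For $j=k,k-1,\ldots,1$, we use this with
\[
\psi(a)=t_1\otimes\cdots\otimes t_{j-1}\otimes a\otimes w_{j+1}\otimes\cdots\otimes w_k,
\]
and then average over the other factors. The resulting $k$ inequalities combine to
\[
\E\,|t_1\otimes\cdots\otimes t_k|_{f,q}^q\leq C^{kq}\,\E\,|w_1\otimes\cdots\otimes w_k|_{f,q}^q.
\]

Let $T$ and $S$ be the sets of values of the tensors on the left and on the right, respectively. Each has at most $|V|^{2k}$ elements. The $\ell_\infty$ norm is multiplicative on elementary tensors, so $S\subseteq\{-1,0,1\}^\Omega$ and $R^k\leq\|t\|_\infty\leq|V|^k$ for $t\in T$. Lemma~\ref{lem:quotient}, with $L=R^k$ and $B=|V|^k$, gives a space $(G,\rho)$ with $c_X(G,\rho)\geq(R/C)^k$. Since $|V|\geq2$,
\[
|G|\leq4|V|^{3k}\bigl(2|V|^{2k}+1\bigr)^{L-1}\leq|V|^{5kL}.\qedhere
\]
\end{proof}

\section{The distortion bounds with optimal exponent}\label{sec:proof}

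\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\bf Step I. The spaces $G_k$.} Fix $k\geq2$, and let $\Omega$ and $w$ be as in Theorem~\ref{thm:sparse}. Apply Lemma~\ref{lem:quotient} to the set $S$ of values of $w$, with
\[
T=\{2^ke_I:I\in\Omega\},\qquad L=B=2^k.
\]
Denote the resulting space by $(G_k,\rho_k)$. It does not depend on the target. Theorem~\ref{thm:sparse} verifies \eqref{eq:hypothesis} with $q=2$ and $C=4e$. Therefore
\begin{equation}\label{eq:lower}
c_X(G_k,\rho_k)\geq\frac{2^k}{4e}\qquad\text{for every $\CAT$ space }X.
\end{equation}

{\bf Step II. Counting points.} Since $\log(2k)\leq k$ and $k\geq2$,
\[
\log(2|S|+1)\leq\log3+32k^4\log(2k)\leq33k^5,
\]
and
\[
\log(4B|T|)=\log4+k\log(32k^2)\leq33k^5.
\]
Lemma~\ref{lem:quotient}(b) now gives $|G_k|\leq\exp(33k^52^k)$ and, for every integer $r\geq0$,
\begin{equation}\label{eq:growth}
\bigl|\{g\in G_k:\rho_k(g,0)\leq r\}\bigr|\leq\exp(33k^5r).
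\end{equation}

{\bf Step III. The choice of $k$.} For large $N$, let $k\geq2$ be the largest integer with $33k^52^k\leq\log N$. Then $|G_k|\leq N$ and $k\leq\log_2\log N$. By maximality,
\[
2^k>\frac{\log N}{66(k+1)^5}.
\]
Thus \eqref{eq:lower} proves the theorem for large $N$. For the finitely many remaining values of $N$, take the group with two elements and decrease $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(i) We may assume that $\Gamma,K\geq1$. Put
\[
\lambda=\log\log N,\qquad n=\lceil e^{\sqrt\lambda}\rceil,\qquad M=Kn^{1/q},
\]
and choose an even $m\leq M$ for which \eqref{eq:cotype} holds. Make $V=\Z_m^n$ a graph by joining distinct points that differ by an element of $\{-1,0,1\}^n$. Then \eqref{eq:cotype} is an $(R,C_0)$-inequality on $V$, with
\[
R=\frac m2\leq M,\qquad C_0=\frac{\Gamma m}{n^{1/q}},\qquad\frac R{C_0}=\frac M{2K\Gamma}.
\]

Let $k=\lfloor(\lambda-3\sqrt\lambda)/\log M\rfloor$. For large $N$ we have $\sqrt\lambda/q\leq\log M\leq2\sqrt\lambda$. Hence $1\leq k\leq q\sqrt\lambda$ and $5kn\log M\leq e^{3\sqrt\lambda}$. It follows that
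\[
5kR^k\log|V|\leq e^{3\sqrt\lambda}M^k\leq e^\lambda=\log N.
\]
Proposition~\ref{prop:tensor} therefore gives
\[
D_N(X)\geq\frac{M^k}{(2K\Gamma)^k}
\geq\frac{e^{\lambda-3\sqrt\lambda}}{M(2K\Gamma)^{q\sqrt\lambda}}
\geq e^{-(5+q\log(2K\Gamma))\sqrt\lambda}\log N.
\]

(ii) Write $\alpha=\alpha(X)$. Suppose that $X$ satisfies an $(R,C)$-inequality with $R\geq2$ on some graph. As $N\to\infty$, the largest $k$ allowed in Proposition~\ref{prop:tensor} is $(1+o(1))\log\log N/\log R$. Hence $\alpha\geq\log(R/C)/\log R$, that is,
\begin{equation}\label{eq:constant}
C\geq R^{1-\alpha}.
\end{equation}

Now fix a finite connected graph $V$ and an integer $R$ with $2\leq R\leq\operatorname{diam}V$. Put $C=R^{1-\alpha}/2$. To each $f:V\to\ell_q(X)$ associate the real vector with entries
\[
\|f(u)-f(u')\|^q-C^q\|f(v)-f(v')\|^q,
\]
indexed by the quadruples with $d_V(u,u')\geq R$ and $d_V(v,v')=1$. These vectors form a convex cone, because maps can be rescaled and $\ell_q(X)\oplus_q\ell_q(X)$ is isometric to $\ell_q(X)$.

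Suppose that this cone misses the open positive orthant. The separation theorem then gives a probability measure on the quadruples under which every vector of the cone has nonpositive mean. Its two marginals give an $(R,C)$-inequality for $\ell_q(X)$, and hence for $X$. This contradicts \eqref{eq:constant}. So some $f$ has all entries positive. After rescaling, $f$ is $1$-Lipschitz and
\begin{equation}\label{eq:onescale}
\|f(u)-f(u')\|\geq\tfrac12R^{1-\alpha}\qquad\text{whenever }d_V(u,u')\geq R.
\end{equation}
Such a map also exists for $R=1$, since $\ell_q(X)$ contains an infinite equilateral set.

Let $f_j$ be a $1$-Lipschitz map satisfying \eqref{eq:onescale} for $R=2^j$, where $1\leq2^j\leq\operatorname{diam}V$. Put $\gamma=1-\alpha-\theta>0$, and let $F$ be the $\ell_q$-direct sum of the maps $2^{-j\gamma}f_j$. Then $\|F\|_{\Lip}\leq(1-2^{-\gamma q})^{-1/q}$. If $2^j\leq d_V(u,v)<2^{j+1}$, then
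\[
\|F(u)-F(v)\|\geq\tfrac12\,2^{j\theta}\geq\tfrac14\,d_V(u,v)^\theta.
\]
The map $(1-2^{-\gamma q})^{1/q}F$ has the required properties.
\end{proof}

We finish with an application to groups. The \emph{compression} of a Lipschitz map $h$ from a finitely generated group $\mathcal G$, equipped with a word metric $d_{\mathcal G}$, into a metric space is
\[
\omega_h(t)=\inf\bigl\{d(h(g),h(g')):d_{\mathcal G}(g,g')\geq t\bigr\}.
\]
Amenable groups with poor compression in Banach spaces were constructed by Austin \cite{Austin} and by Olshanskii and Osin \cite{OO}. We follow the method of \cite{OO}, with the spaces $G_k$ in place of expanders.

We use the following embedding theorem \cite[Theorem~1.1]{OO}. Let $H$ be a solvable group with an integer-valued left-invariant metric whose balls grow at most exponentially. Then $H$ is a subgroup of a finitely generated solvable group $\mathcal G$, and the restriction of $d_{\mathcal G}$ to $H$ is bi-Lipschitz equivalent to the given metric.

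\begin{corollary}\label{cor:group}
There are an infinite finitely generated solvable group $\mathcal G$ and a constant $C$ such that every Lipschitz map $h$ from $\mathcal G$ into a $\CAT$ space satisfies
\[
\omega_h(t)\leq C\|h\|_{\Lip}(\log t)^5\qquad(t\geq2).
\]
\end{corollary}

\begin{proof}
Give the abelian group $H=\bigoplus_{k\geq2}G_k$ the invariant metric
\[
d_H(g,g')=\sum_{k\geq2}34k^5\rho_k(g_k,g'_k).
\]
By \eqref{eq:growth},
\[
\sum_{g\in H}e^{-d_H(g,0)}\leq\prod_{k\geq2}\sum_{r\geq0}e^{-k^5r}<\infty.
\]
Hence a ball of radius $r$ in $H$ has $O(e^r)$ points. Let $\mathcal G\supseteq H$ be the group given by the embedding theorem, and choose $\kappa\geq1$ with $\kappa^{-1}d_H\leq d_{\mathcal G}\leq\kappa d_H$ on $H$.

Given $t\geq2$, let $k\geq2$ be the least integer with $2^k\geq\kappa t$. The restriction of $h$ to $(G_k,\rho_k)$ has Lipschitz constant at most $34\kappa k^5\|h\|_{\Lip}$. By Theorem~\ref{thm:sparse} and Lemma~\ref{lem:quotient}(c), there are $g,g'\in G_k$ with $\rho_k(g,g')=2^k$ and
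\[
d(h(g),h(g'))\leq136e\,\kappa k^5\|h\|_{\Lip}.
\]
Since $d_{\mathcal G}(g,g')\geq2^k/\kappa\geq t$ and $k=O(\log t)$, the estimate follows.
\end{proof}

\end{document}
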